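\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{theo}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\mathrm e}
\newcommand{\one}{\mathbf 1}
\newcommand{\kC}{\mathcal C}
\newcommand{\kO}{\mathcal O}
\newcommand{\kK}{\mathcal K}
\newcommand{\kL}{\mathcal L}
\newcommand{\kZ}{\mathcal Z}
\newcommand{\BIS}{\textup{\#BIS}}
\newcommand{\Ferro}{\mathrm{Ferro}}

\title[Rapid mixing or hardness]{Spin systems on general graphs:\\ rapid mixing or computational hardness}
\author{Claude}
\date{Autonomous unpublished manuscript}

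\begin{document}

\begin{abstract}
Consider a spin system with any finite number of spin values and a positive invertible interaction matrix, on graphs of maximum degree $\Delta\ge3$. We allow arbitrary boundary conditions, and external fields from a fixed box, which may be arbitrarily small.

We prove that only two behaviors occur. Either the Glauber dynamics mixes in polynomial time on every instance, or its worst-case mixing time is exponential and approximating the partition function is \BIS-hard. No parameter values are excluded, not even critical ones. The same method shows that every ferromagnetic two-spin system with a uniform field, on multigraphs of unbounded degree and without boundary conditions, has an FPRAS or is \BIS-equivalent. The two cases can alternate arbitrarily often as the field grows. Hence the single threshold conjectured by Liu, Lu and Zhang does not exist, unless \BIS{} has an FPRAS.
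\end{abstract}

\maketitle

\section{Introduction}

Spin systems come from the study of phase transitions, and they have become the standard testing ground for approximate counting and sampling. For antiferromagnetic systems with two spin values, the two subjects meet exactly. The partition function can be approximated efficiently inside the uniqueness region of regular trees \cite{W,SST,LLY}, and approximating it is NP-hard in the non-uniqueness region \cite{S10,SS,GSV16}.

It has remained open whether such a {\em computational phase transition} exists in general. With three or more spin values, uniqueness on the tree need not imply uniqueness on other graphs \cite{S08}, so even a candidate for the boundary is lacking. For ferromagnetic two-spin systems, the classification begun by Goldberg, Jerrum and Paterson \cite{GJP} is also incomplete.

We approach these questions through an idea of Can, van der Hofstad and Kumagai \cite{CHK}. They treat the annealed Ising model on the configuration model as a generalized Curie-Weiss model. The critical points of its fixed-spin pressure are the fixed points of the tree recursion, and a valley in this pressure causes metastability. We apply this idea to a configuration model whose vertices are replaced by copies of an {\em arbitrary finite graph}, which removes the need for trees to be the worst case. Our contributions are the following:
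\begin{itemize}
\item[(a)] For positive invertible interactions on graphs of bounded degree, we prove a dichotomy between polynomial mixing on one side, and exponential mixing together with \BIS-hardness on the other.
\item[(b)] We prove a dichotomy for all ferromagnetic two-spin systems with a uniform field, and show that it is not described by a threshold.
\item[(c)] In both settings, the two sides are separated by the susceptibility of a finite graph, measured only at its free half-edges.
\end{itemize}

We define the models in Section \ref{sec-def}, review earlier work in Section \ref{sec-prev}, state the results in Section \ref{sec-res} and comment on them in Section \ref{sec-disc}.

\subsection{Spin systems, Glauber dynamics and cells}\label{sec-def}

\subsubsection{Spin systems}
Fix $q\ge2$. Throughout, $A$ is a symmetric invertible $q\times q$ matrix with positive algebraic entries. A {\em field} is a non-zero vector in $[0,\infty)^q$. A {\em system} is a finite multigraph $G=(V,E)$ with a field $\lambda_v$ at each vertex. For $\sigma\in[q]^V$, set
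\[
w(\sigma)=\prod_{v\in V}\lambda_v(\sigma_v)\prod_{uv\in E}A(\sigma_u,\sigma_v),\qquad Z=\sum_\sigma w(\sigma),\qquad \mu=w/Z .
\]
A vertex is {\em pinned} if its field is a coordinate vector. Pinned vertices represent boundary conditions.

Let $\Lambda\subset(0,\infty)^q$ be a non-empty compact set that is the closure of its interior, for example a small box. We write $\kC=\kC(A,\Delta,\Lambda)$ for the class of systems on simple graphs of maximum degree at most $\Delta$ in which each vertex is pinned or has a field in $\Lambda$. Inputs to algorithms have rational fields.

\subsubsection{Glauber dynamics and approximate counting}
The Glauber dynamics runs on the support of $\mu$. Each step picks a uniform vertex and resamples its spin given the others. Its mixing time $\tmix$ is the number of steps needed to come within total variation distance $\tfrac14$ of $\mu$ from every initial state.

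An FPRAS approximates $Z$ to relative error $\varepsilon$, with probability at least $\tfrac34$, in time polynomial in the input size and $1/\varepsilon$. The problem \BIS{} is to count the independent sets of a bipartite graph. A problem is \BIS-hard if there is an FPRAS for \BIS{} that uses an approximation oracle for that problem, and \BIS-equivalent if the converse also holds \cite{DGGJ}. It is conjectured that \BIS{} has no FPRAS.

\subsubsection{Cells}
Let $Y=(y_1,\dots,y_q)$ be a basis of $\R^q$ made of positive vectors. A {\em cell} $H$ is a system together with a list of {\em terminals} $(v_i,a_i)\in V\times[q]$, $i\in[k]$, where repetitions are allowed. A terminal is a half-edge at $v_i$ through which $v_i$ receives the extra field $y_{a_i}$. The measure and the {\em susceptibility} of the cell are
\[
\mu_H(\sigma)\propto w(\sigma)\prod_{i}y_{a_i}(\sigma_{v_i}),\qquad
\chi(H)=\max\Big\{\Var_{\mu_H}\Big(\sum_i\phi_i(\sigma_{v_i})\Big)\colon \sum_i|\phi_i|^2\le1\Big\},
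\]
where $\phi_i\in\R^q$ and $|\cdot|$ is the Euclidean norm. A cell is {\em admissible} if its system lies in $\kC$ and all degrees, half-edges included, are at most $\Delta$.

\subsection{Previous results about the complexity of spin systems}\label{sec-prev}
For $q\ge3$, Galanis, \v Stefankovi\v c and Vigoda \cite{GSV15} proved NP-hardness for antiferromagnetic systems, under conditions on the dominant phases of random regular bipartite graphs. With Yang \cite{GSVY}, they proved \BIS-hardness of the ferromagnetic Potts model beyond its order-disorder point. On random regular graphs, the Potts Glauber dynamics is fast in the uniqueness region \cite{BGPZ} and exponentially slow beyond it \cite{COG}. We know of no earlier theorem that matches algorithms with hardness for general $A$.

For two spin values, labeled $0$ and $1$, write
\[
A(0,0)=\gamma,\qquad A(0,1)=1,\qquad A(1,1)=\beta,\qquad \lambda_v=(1,\lambda).
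\]
The system is ferromagnetic if $\beta\gamma>1$. Let $\Ferro(\beta,\gamma,\lambda)$ be the problem of approximating $Z$ on a given multigraph. Jerrum and Sinclair \cite{JS} gave an FPRAS for $\beta=\gamma$, so by symmetry we assume $\beta<\gamma$. The problem always reduces to \BIS{} \cite{GJ07}. Put
\[
d_c=\frac{2\sqrt{\beta\gamma}}{\sqrt{\beta\gamma}-1}.
\]
An FPRAS is known for $\lambda\le\gamma/\beta$ \cite{GJP,LLZ}. Guo and Lu \cite{GL} reached $\lambda<(\gamma/\beta)^{d_c/2}$ when $\beta\le1$, and further algorithms appear in \cite{GLL,FGY}.

Liu, Lu and Zhang \cite{LLZ} proved \BIS-hardness for all sufficiently large $\lambda$, and in particular whenever $\lambda(\beta-1)>\gamma-1$. They conjectured that for each $\beta<\gamma$ there is a critical field, with an FPRAS below it and \BIS-equivalence above it.

\subsection{Main results}\label{sec-res}

\subsubsection{Main results for general spin systems}

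\begin{theo}[Rapid mixing or hardness]\label{thm-main}
There are a basis $Y$ and a constant $K$, depending only on $A$ and $\Lambda$, such that the following holds for every $\Delta\ge3$.
\begin{itemize}
\item[(i)] If $\chi(H)\le K$ for every admissible cell, then there is a constant $C$ such that $\tmix\le Cn^C$ for every $n$-vertex system in $\kC$. Moreover, $Z$ has an FPRAS on $\kC$.
\item[(ii)] Otherwise, there are $c>0$ and arbitrarily large $n$-vertex systems in $\kC$ with $\tmix\ge\e^{cn}$. Moreover, approximating $Z$ on $\kC$ is \BIS-hard.
\end{itemize}
\end{theo}

The theorem has an immediate consequence that does not mention cells.

\begin{cor}[The dynamical and computational transitions coincide]
The worst-case mixing time on $\kC$ is polynomial if and only if it is $\e^{o(n)}$. If \BIS{} has no FPRAS, this happens if and only if $Z$ has an FPRAS on $\kC$.
\end{cor}

\subsubsection{Main results for ferromagnetic two-spin systems}
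The next two theorems involve neither boundary conditions nor varying fields. The parameters are positive algebraic numbers with $\beta<\gamma$ and $\beta\gamma>1$.

\begin{theo}[Dichotomy for a uniform field]\label{thm-two}
There are a basis $Y$ and a constant $K$, depending on $\beta,\gamma,\lambda$, with the following property. If $\lambda(\beta-1)<\gamma-1$, and $\chi(H)\le K$ for every cell all of whose vertices have field $(1,\lambda)$, then $\Ferro(\beta,\gamma,\lambda)$ has an FPRAS. In all other cases it is \BIS-equivalent.
\end{theo}

\begin{theo}[Absence of a single threshold]\label{thm-alt}
Let $d>d_c$ be an integer.
\begin{itemize}
\item[(i)] For $\lambda=(\gamma/\beta)^{d/2}$, the problem $\Ferro(\beta,\gamma,\lambda)$ is \BIS-equivalent.
\item[(ii)] For $\lambda=(\gamma/\beta)^{d/2+1/4}$, it has an FPRAS, provided that $\gamma/\beta$ is large enough in terms of $\beta\gamma$ and $d$.
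\end{itemize}
\end{theo}

Fixing $\beta\gamma$ and taking $\gamma/\beta$ large gives arbitrarily many alternations. Thus the conjecture of \cite{LLZ} is false, unless \BIS{} has an FPRAS, in which case there is no transition at all. For $\beta<1$, which includes these examples, both theorems also hold when inputs and cells are restricted to simple graphs.

\subsection{Discussion}\label{sec-disc}

\paragraph{\bf Slow mixing implies hardness.}
By Theorem \ref{thm-main}, any superpolynomial mixing lower bound in $\kC$ is a hardness result. For example, by \cite{COG}, the ferromagnetic Potts model with boundary conditions and fields arbitrarily close to constant is \BIS-hard as soon as the uniqueness point is passed. By \cite{KPPY}, the same holds for the low-temperature Ising model near any field strictly below the critical field studied in \cite{CHK}.

\medskip
\paragraph{\bf The assumptions.}
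Boundary conditions cannot be dropped from Theorem \ref{thm-main}: the low-temperature Ising model with small positive fields mixes slowly but has an FPRAS \cite{JS}. Nor can \BIS-hardness be replaced by NP-hardness, unless approximating \BIS{} is NP-hard. Our proof does not cover singular matrices or hard constraints, such as proper colorings. It also does not cover a set $\Lambda$ consisting of one point.

\medskip
\paragraph{\bf The nature of the criterion.}
A single finite cell certifies hardness. The tractable case, however, is a condition on infinitely many cells. We give no closed formula for the boundary, and we do not know whether the criterion is decidable.

\medskip
\paragraph{\bf Origin of the methods.}
Our algorithm uses variance conservation along a localization process \cite{ALO,CE}, applied to an edge representation of Edwards-Sokal type \cite{ES}. Related processes give polynomial mixing at criticality in \cite{CCYZ,CJMYZ}. The step we add is an exchange argument, which needs covariance bounds only at edges that have already been cut. These are the places where a hardness reduction has room to attach edges.

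Random gadgets with several phases go back to \cite{MWW,S10}. Bounding their moments by multiplicative norms follows \cite{GSV15,GSVY}, and the tensor inequality we use appears in \cite{ZCH}. Tuning a gadget with the oracle is an idea of \cite{GJ12}. Building fields by a contracting recursion is an idea of \cite{LLZ}.

\medskip
\paragraph{\bf Organisation of the proof.}
Section \ref{sec-prelim} defines $Y$ and $K$, and Section \ref{sec-fast} proves Theorem \ref{thm-main}(i). Section \ref{sec-ann} studies the configuration model built from a cell, and Section \ref{sec-hard} uses it to prove Theorem \ref{thm-main}(ii). Section \ref{sec-two} treats two-spin systems. The constants $c,C>0$ may change from line to line. Products, quotients and square roots of vectors are taken entrywise.

\section{Preliminaries: Long paths and terminal fields}\label{sec-prelim}

Fix a non-empty open cone $\kO\subset(0,\infty)^q$. For Theorem \ref{thm-main}, it is the cone generated by an open rational box inside $\Lambda$. Rescaling a field only multiplies $Z$ by a known constant, so all fields in $\kO$ are available.

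\begin{lem}[A field with simple spectrum]
There is a rational $\lambda_0\in\kO$ such that the eigenvalues of $A\,\diag(\lambda_0)$ have distinct absolute values.
\end{lem}

\begin{proof}
The polynomial $F(x)=\det(I-A\,\diag(x))$ has degree one in each variable, so a non-trivial factorization would split the variables into two groups. For $a,b$ in different groups, the coefficient of $x_ax_b$ would then be $A(a,a)A(b,b)$. It is in fact $A(a,a)A(b,b)-A(a,b)^2$. Hence $F$ is irreducible over $\mathbb C$.

Neither $F(-x)$ nor $\sum_ax_a\partial_aF(x)$ is a multiple of $F$, as the constant and linear terms show. So each has a common zero set with $F$ of dimension at most $q-2$. The lines through the origin that meet one of these two sets lie in a proper algebraic subset of $\mathbb C^q$. Choose $\lambda_0$ outside it. Then $t\mapsto F(t\lambda_0)$ has no double root and no pair of opposite roots. Its roots are the reciprocals of the eigenvalues, which are real and non-zero.
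\end{proof}

Let $D_0=\diag(\lambda_0)$. Order the eigenvalues of $AD_0$ as $\theta_1>|\theta_2|>\dots>|\theta_q|>0$, and choose eigenvectors with $\psi_i^{\mathsf T}D_0\psi_j=\delta_{ij}$ and $\psi_1>0$. A path with $L$ edges whose inner vertices have field $\lambda_0$ acts on its two ends through the invertible matrix
\begin{equation}\label{path}
B_L=(AD_0)^{L-1}A=\sum_j\theta_j^L\psi_j\psi_j^{\mathsf T}.
\end{equation}

Let $\kK$ be the set of probability vectors in the cone spanned by the columns of $B=B_\ell$. It is compact and convex, and it shrinks to a multiple of $\psi_1$ as $\ell\to\infty$. We can therefore fix $\ell\ge2$, and a rational basis $p_1,\dots,p_q$ of positive vectors close to $\lambda_0\psi_1^2$, such that
\begin{equation}\label{room}
p_a/(\xi\psi_1)\in\kO\qquad\text{for all }a\in[q],\ \xi\in\kK .
\end{equation}
Define
\begin{equation}\label{defYK}
y_a=Bp_a,\qquad P_a(r,s)=\frac{B(r,s)p_a(s)}{y_a(r)},\qquad K=2\max_a\|P_a^{-1}\|^2 .
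\end{equation}
Then $Y=(y_a)$ is a basis of positive vectors, and each $P_a$ is an invertible stochastic matrix. Here $\|\cdot\|$ is the Euclidean operator norm.

\section{Bounded susceptibility and rapid mixing: Proof of Theorem \ref{thm-main}(i)}\label{sec-fast}

\subsection{Revealing the edges one at a time}\label{sec-reveal}
Suppose that $A=\sum_\omega A_\omega$ is a finite sum of non-negative matrices, indexed by {\em outcomes} $\omega$. We require that for every $(a,b)\in[q]^2$ there is a {\em cut} outcome, whose matrix $A_{ab}$ is a positive multiple of $y_ay_b^{\mathsf T}$. One other outcome may be designated as {\em merge}. This is needed only in Section \ref{sec-two}.

Take a system with $m\ge1$ edges, oriented arbitrarily. Sample $\sigma\sim\mu$ and visit the edges in uniformly random order. An edge $uv$ is {\em idle} if $u=v$, or if $u$ and $v$ are already joined by merged edges. An idle edge receives no outcome. Any other edge receives the outcome $\omega$ with probability $A_\omega(\sigma_u,\sigma_v)/A(\sigma_u,\sigma_v)$.

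The {\em history} $\tau_t$ lists the first $t$ edges and their outcomes. For a history $\tau$ of length $t$, obtain $w_\tau$ from $w$ by replacing $A$ with $A_\omega$ on each edge with outcome $\omega$, and let $Z_\tau=\sum_\sigma w_\tau(\sigma)$. Then
\begin{equation}\label{hist}
\mathbb P(\tau_t=\tau)=\frac{(m-t)!}{m!}\,\frac{Z_\tau}{Z},
\end{equation}
and the conditional law of $\sigma$ is $\mu_\tau=w_\tau/Z_\tau$. We impose two conditions on all histories of positive probability:
\begin{itemize}
\item[(C1)] Given the history and the next edge, each outcome has probability $0$ or at least $c_0>0$.
\item[(C2)] If $v_1,v_2,\dots$ lists the ends of the cut edges, then $\Var_{\mu_\tau}(\sum_i\phi_i(\sigma_{v_i}))\le K\sum_i|\phi_i|^2$ for all $\phi_i\in\R^q$.
\end{itemize}

\begin{prop}[Conservation of variance]\label{prop-var}
Under \textup{(C1)} and \textup{(C2)}, every function $f$ satisfies
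\[
\Var_\mu(f)\le(\e m)^{C}\,\E\,\Var_{\mu_{\tau_m}}(f),
\]
where $C$ depends only on the decomposition, $c_0$ and $K$.
\end{prop}

\begin{proof}
Let $\Phi_t=\E\,\Var_{\mu_{\tau_t}}(f)$. For an edge $e=uv$, put
\[
I_\tau(e)=\sum_{x\in\{u,v\}}\sum_{s\in[q]}\Cov_{\mu_\tau}(f,\one_{\{\sigma_x=s\}})^2 .
\]
Apply Cauchy-Schwarz and (C2) with $\phi_i(s)=\Cov_{\mu_\tau}(f,\one_{\{\sigma_{v_i}=s\}})$. This gives
\begin{equation}\label{bessel}
\sum_{e\text{ cut in }\tau}I_\tau(e)\le K\,\Var_{\mu_\tau}(f).
\end{equation}

{\em The loss in one step.} Fix $\tau$ of length $t$ and a next edge $e=uv$ that is not idle. Write $\tau\omega$ for the extended history, $r_\omega=Z_{\tau\omega}/Z_\tau$ and $f_\omega=\mu_{\tau\omega}(f)$. The expected loss of variance is at most $\sum_\omega r_\omega(f_\omega-f_{11})^2$.

The cut matrices span all $q\times q$ matrices, so $A_\omega=\sum_{a,b}c^\omega_{ab}A_{ab}$ for fixed real coefficients. By linearity,
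\[
r_\omega(f_\omega-f_{11})=\sum_{a,b}c^\omega_{ab}\,r_{ab}(f_{ab}-f_{11}).
\]
By (C1), the loss is thus at most $C\max_{a,b}(f_{ab}-f_{11})^2$. With $g=(y_1/y_a)(\sigma_u)$, we have
\[
f_{1b}-f_{ab}=\Cov_{\mu_{\tau(ab)}}(f,g)\big/\mu_{\tau(ab)}(g),
\]
so $(f_{1b}-f_{ab})^2\le CI_{\tau(ab)}(e)$. Using $v$ in the same way gives $(f_{11}-f_{1b})^2\le CI_{\tau(1b)}(e)$. Cut matrices are positive, so $r_{ab}\ge c_0$, and the loss is at most $C\sum_{a,b}r_{ab}I_{\tau(ab)}(e)$. Idle edges cause no loss. Writing $e_j$ for the $j$th edge visited, we obtain
\begin{equation}\label{loss}
\Phi_t-\Phi_{t+1}\le C\,\E\big[I_{\tau_{t+1}}(e_{t+1})\one_{\{e_{t+1}\text{ is cut}\}}\big].
\end{equation}

{\em The exchange.} Take a history of length $t+1$ whose last edge is cut, and move this edge to position $j\le t+1$. It is still not idle there, and the status of every other edge is unchanged. So the result is a history with the same weight $w_\tau$, and by \eqref{hist} with the same probability. The map is injective for each $j$. Hence \eqref{loss} remains true with $e_j$ in place of $e_{t+1}$. Averaging over $j$ and using \eqref{bessel} gives
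\[
\Phi_t-\Phi_{t+1}\le\frac{CK}{t+1}\,\Phi_{t+1}.
\]
Therefore $\Phi_0\le\Phi_m\prod_{t=1}^m(1+CK/t)\le(\e m)^{CK}\Phi_m$.
\end{proof}

\subsection{Verifying the conditions: Proof of Theorem \ref{thm-main}(i)}\label{sec-verify}
Take $A_{ab}=\varepsilon y_ay_b^{\mathsf T}$, with $\varepsilon>0$ so small that $A-\sum_{a,b}A_{ab}$ is positive. Split this remainder into $q^2$ matrices with one non-zero entry each. There is no merge outcome.

A cut replaces an edge by two terminals. Any other outcome deletes the edge and pins both ends. So for a system in $\kC$, each $\mu_\tau$ is the measure of an admissible cell, and (C2) holds. Degrees are bounded and $\Lambda$ is compact, so each unpinned vertex takes each value with conditional probability bounded below. This gives (C1).

The measure $\mu_{\tau_m}$ is a product measure. By the Efron-Stein inequality and the law of total variance,
\[
\E\,\Var_{\mu_{\tau_m}}(f)\le\sum_v\E\,\Var(f\mid\tau_m,\sigma_{V\setminus v})\le\sum_v\E\,\Var(f\mid\sigma_{V\setminus v}).
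\]
The last sum is $n$ times the Dirichlet form of the Glauber dynamics. By Proposition \ref{prop-var}, the inverse spectral gap is at most $n(\e\Delta n)^C$. Since $\mu\ge\e^{-Cn}$ on its support, the mixing time is polynomial \cite[Chapter 12]{LPW}.

Finally, $Z(G-uv)/Z(G)=\mu(1/A(\sigma_u,\sigma_v))$ is the mean of a variable bounded away from $0$ and $\infty$, and $\kC$ is closed under edge deletion. Estimating these ratios by sampling, one edge at a time, gives an FPRAS. \qed

\section{The annealed pressure of a cell: Coexistence of phases}\label{sec-ann}

In this section and the next, $H$ is a fixed cell with algebraic fields, $k$ terminals and $\chi(H)>K$. It need not be admissible. Constants may depend on $H$.

\subsection{A generalized Curie-Weiss model}
Replace each terminal of $H$ by an {\em arm}, that is, a path with $\ell$ edges and inner fields $\lambda_0$. Given the spins $s\in[q]^k$ at the free ends of the arms, the total weight is
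\[
T(s)=\sum_\sigma w(\sigma)\prod_iB(\sigma_{v_i},s_i)>0 .
\]

For even $N$, take $N$ copies of this graph. Independently for each $i\in[k]$, pair the $N$ free ends of the $i$th arms uniformly at random. Identify each pair to a single vertex, called a {\em junction} of type $i$. We call the result a {\em gadget}.

For a choice of $\xi\in\kK^k$, we give the junctions of type $i$ the effective field
\[
h_i=p_{a_i}/\xi_i .
\]
This is done using only fields in $\kO$. Attach to each junction a {\em tail}, which is a pendant path with fields $\lambda_0$. For a large fixed length, the tail acts as a field close to a multiple of $\psi_1$. By \eqref{room}, some field in $\kO$ at the junction makes the product equal to $h_i$.

Put $T_h(s)=T(s)\prod_i\sqrt{h_i(s_i)}$. The {\em type} of a configuration is the empirical law $\nu$, on $[q]^k$, of the end spins of the $N$ copies. Let $\nu_i$ be its marginals and $Z_N(\nu)$ the total weight of type $\nu$. Write $Z_N=\sum_\nu Z_N(\nu)$, and let $S$ denote entropy.

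If all $N\nu_i(r)$ are even, the $i$th pairing joins only equal spins with probability
\[
\frac{\prod_r(N\nu_i(r)-1)!!}{(N-1)!!}\asymp\e^{-NS(\nu_i)/2}.
\]
Otherwise this probability is zero. Hence, for types with even marginal counts,
\begin{equation}\label{first}
\E Z_N(\nu)=N^{O(1)}\e^{N\hat\varphi(\nu)},\qquad
\hat\varphi(\nu)=\nu(\log T_h)+S(\nu)-\frac12\sum_iS(\nu_i).
\end{equation}
As in \cite{CHK}, the annealed model is a generalized Curie-Weiss model, here with pressure $\hat\varphi$.

Now $-S(\nu_i)/2$ is the maximum of $\nu_i(\log x_i)$ over non-negative unit vectors $x_i$, attained only at $x_i=\sqrt{\nu_i}$. Exchanging the two maxima gives
\begin{equation}\label{norm}
\varphi^\star:=\max\hat\varphi=\log\|T_h\|,\qquad
\|T_h\|:=\max_{x_i\ge0,\ |x_i|=1}\ \sum_sT_h(s)\prod_ix_i(s_i).
\end{equation}
The maximizers of the two problems correspond through $x_i=\sqrt{\nu_i}$ and $\nu\propto T_h\prod_ix_i$. At a maximizer, $x_i$ is proportional to the gradient of the form in $x_i$. Thus $x_i\propto\sqrt{h_i}\,\xi_i'$ for some $\xi_i'\in\kK$, and
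\begin{equation}\label{fixed}
\nu(s)\propto T(s)\prod_i(h_i\xi_i')(s_i).
\end{equation}
The vectors $\xi_i'$ form a fixed point of the recursion on the infinite tree of cells. In particular, maximizers have full support and are determined by their marginals.

\begin{lem}[Two global maximizers]\label{lem-two}
For some algebraic $\xi\in\kK^k$, the pressure $\hat\varphi$ has at least two global maximizers.
\end{lem}

\begin{proof}
Suppose that the maximizer is unique for every $\xi\in\kK^k$. It then depends continuously on $\xi$, and so does $\xi'$. By Brouwer's theorem, $\xi'=\xi$ for some $\xi$. By \eqref{fixed}, the maximizer for this $\xi$ is
\[
\pi(s)\propto T(s)\prod_ip_{a_i}(s_i).
\]
One samples from $\pi$ by drawing $\sigma\sim\mu_H$, and then $s_i\sim P_{a_i}(\sigma_{v_i},\cdot)$ independently.

Let $(\phi_i)$ attain $\chi(H)$, and set $g_i=P_{a_i}^{-1}\phi_i$ and $g=\sum_ig_i(s_i)$. Conditioning on $\sigma$ and using \eqref{defYK},
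\[
\Var_\pi(g)\ge\chi(H)>K\ge2\sum_i|g_i|^2\ge2\sum_i\Var_\pi(g_i).
\]
Let $\bar g_i=\pi(g\mid s_i)$. Since $\Var_\pi(g)=\sum_i\Cov_\pi(g_i,\bar g_i)$, Cauchy-Schwarz gives
\[
\sum_i\Var_\pi(\bar g_i)\ge\frac{\Var_\pi(g)^2}{\sum_i\Var_\pi(g_i)}>2\Var_\pi(g).
\]
The second derivative of $\hat\varphi$ at $\pi$ in the direction $(g-\pi(g))\pi$ equals $-\Var_\pi(g)+\frac12\sum_i\Var_\pi(\bar g_i)$. This is positive, a contradiction.

By \eqref{norm}, the set of $\xi$ with two maximizers is semi-algebraic over the real algebraic numbers. Being non-empty, it contains an algebraic point, by the Tarski-Seidenberg principle \cite{BCR}.
\end{proof}

\subsection{An order parameter and weak links}
Fix $\xi$ as in Lemma \ref{lem-two}. After relabeling, two maximizers have different first marginals. For a field $\lambda'$ near $\lambda_0$, define
\[
\Psi=A(\lambda'\psi_2)/A(\lambda'\psi_1)\in\R^q .
\]
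As a rational function of $\lambda'$, the entry $\Psi(r)$ has a pole along the hyperplane $\sum_sA(r,s)\psi_1(s)\lambda'(s)=0$, because $\psi_2$ is not proportional to $\psi_1$. These hyperplanes are distinct, since $A$ is invertible. So the $q$ entries are linearly independent functions of $\lambda'$.

We can thus fix a rational $\lambda'\in\kO$ such that $h_1/A(\lambda'\psi_1)\in\kO$ and $M=\nu_1(\Psi)$ is not constant on the maximizers. Let $M_-<M_+$ be its extreme values there. They are algebraic. Our order parameter is
\[
u=(M-M_-)/(M_+-M_-).
\]
On a gadget, $M$ is the average of $\Psi$ over the $N/2$ junctions of type $1$.

To {\em link} two junctions of type $1$, remove their tails and give them the field $h_1/A(\lambda'\psi_1)$. Then join them by a path with $L+2$ edges, where $L$ is even. The first and last inner vertices have field $\lambda'$, and the others have field $\lambda_0$. By \eqref{path}, if the junctions have spins $r$ and $s$, the link multiplies the weight by
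\begin{equation}\label{link}
\theta_1^L\exp\big(\kappa\Psi(r)\Psi(s)+O(\kappa^{1+\alpha})\big),\qquad\kappa=(\theta_2/\theta_1)^L>0,
\end{equation}
for large $L$ and a constant $\alpha\in(0,1]$.

We can also add a term $bM$ to the log-weight, by multiplying the field at each junction of type $1$ by $\e^{2b\Psi/N}$. The fields stay in $\kO$ when $|b|/N$ is small.

\subsection{From the annealed to the quenched model}
Let $W(u)$ be $\e^{-N\varphi^\star}$ times the weight of the configurations with order parameter $u$. We regard $W$ as a measure on the $N^{O(1)}$ possible values.

\begin{prop}[Both extreme phases are present]\label{prop-gadget}
There are constants $C_0,C_1,c,\varrho>0$ such that, for large even $N$, the following hold.
\begin{itemize}
\item[(i)] With probability at least $N^{-C_0}$,
\begin{equation}\label{lower}
W(|u|\le C_0/N)\,W(|u-1|\le C_0/N)\ge N^{-C_0}.
\end{equation}
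\item[(ii)] With probability at least $1-N^{-C_0-2}$,
\begin{equation}\label{upper}
W(u)\le N^{C_1}\exp\big(-cN\dist(u,[0,1])^\varrho\big)\quad\text{for all }u.
\end{equation}
\end{itemize}
\end{prop}

\begin{proof}
(i) For non-negative tensors $T_1,T_2$ and non-negative matrices $X_i$ of Euclidean norm one,
\[
\sum_{s,s'}T_1(s)T_2(s')\prod_iX_i(s_i,s_i')\le\|T_2\|\sum_sT_1(s)\prod_i|X_i(s_i,\cdot)|\le\|T_1\|\|T_2\| .
\]
The power $Z_N^4$ is the partition function of the same pairings with the tensor $T_h^{\otimes4}$. So \eqref{first} and \eqref{norm} give $\E Z_N^4\le N^C\e^{4N\varphi^\star}$.

Let $\nu^0,\nu^1$ be maximizers with $u=0$ and $u=1$. Round $\nu^0\otimes\nu^1$, by $O(1/N)$, to a type for two configurations in which all counts are even. Let $X$ be $\e^{-2N\varphi^\star}$ times the weight of the pairs of configurations of this type. The pressure for $T_h^{\otimes2}$ is smooth near $\nu^0\otimes\nu^1$, where it equals $2\varphi^\star$. Hence $\E X\ge N^{-C}$, while the fourth moment bound gives $\E X^2\le N^C$. For large $C_0$, the left side of \eqref{lower} is at least $X$. The Paley-Zygmund inequality now proves (i).

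(ii) The maximizers form a compact subset $\mathcal M$ of the open simplex, where $\hat\varphi$ is real analytic. The \L ojasiewicz inequality \cite{BM} gives $\varphi^\star-\hat\varphi(\nu)\ge c\,\dist(\nu,\mathcal M)^\varrho$ near $\mathcal M$, and by compactness everywhere. Also $\dist(u,[0,1])\le C\dist(\nu,\mathcal M)$. Apply \eqref{first} and Markov's inequality to each type.
\end{proof}

\section{Slow mixing and hardness: Proof of Theorem \ref{thm-main}(ii)}\label{sec-hard}

Call a system {\em $H$-built} if it consists of disjoint copies of the system of $H$ and of new vertices, subject to the following rules. New vertices have degree at most $3$ and fields in $\kO$. Each terminal is replaced by an edge to a new vertex. All other added edges join new vertices, and no loops or parallel edges are added. Linked gadgets are $H$-built.

\begin{prop}[One cell suffices]\label{prop-hard}
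\leavevmode
\begin{itemize}
\item[(i)] There are arbitrarily large $n$-vertex $H$-built systems with $\tmix\ge\e^{cn}$.
\item[(ii)] Approximating $Z$ on $H$-built systems is \BIS-hard. The new fields can be taken from a fixed compact subset of $\kO$.
\end{itemize}
\end{prop}

This implies Theorem \ref{thm-main}(ii). Indeed, if an admissible cell has $\chi(H)>K$, then by continuity we may take its fields rational, and all $H$-built systems then lie in $\kC$, up to rescaling.

\subsection{A deep valley: Proof of Proposition \ref{prop-hard}(i)}
Let $4$ divide $N$, and fix a gadget satisfying \eqref{lower} and \eqref{upper}. Each factor in \eqref{lower} is then at least $N^{-C}$. Link the junctions of type $1$ along a uniform perfect matching, with a small fixed $\kappa$.

For a fixed configuration of junction spins, the sum of $\kappa\Psi(r)\Psi(s)$ over the links is $\kappa NM^2/4+O(1)+X$, where $X$ is centered. Exposing the pairs one at a time, the Azuma-Hoeffding bound gives $\E\e^{\pm X}\le\e^{C\kappa^2N}$. Add a linear term in $M$, with coefficient $O(\kappa N)$, so that the total change in log-weight is a constant plus
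\[
-Qu(1-u)+X+O(\kappa^{1+\alpha}N+1),\qquad Q=\kappa N(M_+-M_-)^2/4 .
\]

Let $\langle\cdot\rangle$ be the average in the unlinked gadget, conditioned on either event in \eqref{lower} or on $\{|u-\tfrac12|\le\tfrac14\}$. By Markov's inequality, some matching has $\langle\e^{\pm X}\rangle\le7\e^{C\kappa^2N}$ for all three events and both signs. Also $\langle\e^X\rangle\ge1/\langle\e^{-X}\rangle$.

Up to a common factor, each of the first two events now has weight at least $N^{-C}\e^{-C\kappa^{1+\alpha}N}$. The third has weight at most $N^C\e^{-3Q/16+C\kappa^{1+\alpha}N}$. One Glauber step changes $u$ by $O(1/N)$. So for small $\kappa$, the lighter of the sets $\{u\le\frac12\}$ and $\{u>\frac12\}$ has bottleneck ratio at most $\e^{-cN}$. The system has $O(N)$ vertices, and the claim follows from \cite[Chapter 7]{LPW}. \qed

\subsection{Realizing mean-field interactions}
Let $R$ be a large integer and $N=2R^D$, where $D$ is a sufficiently large integer constant. We assume an approximation oracle for $H$-built systems.

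\begin{lem}[Quadratic interactions]\label{lem-quad}
Let $n\le R$, and let $U(u_1,\dots,u_n)$ be a polynomial of degree at most two. Suppose that its quadratic coefficients are non-negative, and that the absolute values of all coefficients sum to at most $3R^{11}$. Given any gadget, we can estimate
\[
\kZ(U)=\sum_{u_1,\dots,u_n}\e^{U(u_1,\dots,u_n)}\prod_jW(u_j)
\]
to relative error $O(R^{-3})$, in time polynomial in $R$ and with failure probability at most $\e^{-R}$.
\end{lem}

\begin{proof}
Take $n$ copies of the gadget. Up to a constant, $U=\sum_jb_jM_j+\sum_{j\le l}c_{jl}M_jM_l$, where $c_{jl}\ge0$ and the coefficients have total size $O(R^{11})$. Realize the linear terms by fields.

Choose $L$ with $\kappa\asymp R^{-42/\alpha}$. For each $j\le l$, add $\lfloor c_{jl}/\kappa\rfloor$ links. Their ends are independent uniform junctions of type $1$ in copies $j$ and $l$. There are $O(R^{11}/\kappa)$ links, so for large $D$ all ends are distinct with probability $1-o(1)$.

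Fix the junction spins. Let $U'$ be the sum of the constant, the linear terms and the terms $\kappa\Psi(r)\Psi(s)$ of the links. The error terms in \eqref{link} add up to $O(R^{11}\kappa^\alpha)=O(R^{-31})$, and $\E U'=U+O(n^2\kappa)$. By Hoeffding's inequality,
\[
\mathbb P(|U'-\E U'|>R^{-4})\le2\exp\big(-cR^{-8}/(R^{11}\kappa)\big)\le2\e^{-cR^{23}} .
\]
We always have $|U'-U|\le CR^{11}$, so $\E|\e^{U'-U}-1|=O(R^{-4})$.

Sum over configurations and apply Markov's inequality. With probability $1-o(1)$, the linked system has partition function $\kZ(U)(1+O(R^{-3}))$ times an explicit constant. All fixed data are algebraic, so this constant and the fields can be computed to $N$ binary digits in polynomial time. Call the oracle on the rounded system, repeat the construction $O(R)$ times, and take the median.
\end{proof}

\subsection{The reduction: Proof of Proposition \ref{prop-hard}(ii)}
We are given a bipartite graph $\Gamma$ with $n$ vertices and an accuracy $\varepsilon\in(0,1)$. Put $R=\lceil Cn/\varepsilon\rceil$ with $C$ large.

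\medskip
{\em Step 1: Isolating two phases.} For a gadget satisfying \eqref{upper}, set
\[
\tilde W(u)=W(u)\e^{-R^{10}u(1-u)},\quad W_0=\tilde W(|u|\le R^{-5}),\quad W_1=\tilde W(|u-1|\le R^{-5}).
\]
For $u\in[R^{-5},1-R^{-5}]$, we have $\tilde W(u)\le N^{C}\e^{-R^5/2}$. For $\dist(u,[0,1])\ge R^{-10}$, we have $\tilde W(u)\le N^C\exp(CR^{10}-cNR^{-10\varrho})$. For all other $u$, we have $\tilde W(u)\le N^C$. Hence, for large $D$,
\begin{equation}\label{windows}
W_0,W_1\le N^C,\qquad\tilde W\big(\dist(u,\{0,1\})>R^{-5}\big)\le\e^{-R^4}.
\end{equation}

{\em Step 2: Choosing and balancing the gadget.} Sample $\lceil N^{C_0+1}\rceil$ independent gadgets. With probability $1-o(1)$, all satisfy \eqref{upper} and at least one satisfies \eqref{lower}. For each gadget, apply Lemma \ref{lem-quad} to the two polynomials
\[
-R^{10}u(1-u)-Ru\qquad\text{and}\qquad-R^{10}u(1-u)-R(1-u).
\]
By \eqref{windows}, the resulting estimates are
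\[
\hat W_i=W_i(1+O(R^{-3}))+O(N^C\e^{-R}),\qquad i=0,1 .
\]
Keep the gadget with the largest product $\hat W_0\hat W_1$. A gadget satisfying \eqref{lower} has $W_0W_1\ge N^{-C_0}/2$, so the chosen one has $W_0W_1\ge N^{-C_0}/3$. Thus $N^{-C}\le W_i\le N^C$, and both estimates have relative error $O(R^{-3})$. The number $\vartheta=\log(\hat W_0/\hat W_1)$ satisfies $|\vartheta|\le R$ and $\e^\vartheta W_1=W_0(1+O(R^{-3}))$.

\medskip
{\em Step 3: Encoding independent sets.} Write each edge of $\Gamma$ as $jl$, with $j$ on the left and $l$ on the right. Apply Lemma \ref{lem-quad} to
\[
U=-R^{10}\sum_ju_j(1-u_j)+U_1,\qquad U_1=\vartheta\sum_ju_j-R\sum_{jl\in E(\Gamma)}u_j(1-u_l).
\]
We have $|U_1|\le CR^3$. By \eqref{windows}, the terms of $\kZ(U)$ in which some $u_j$ is farther than $R^{-5}$ from $\{0,1\}$ sum to at most $nN^{Cn}\e^{CR^3-R^4}$. This is at most $\e^{-R}W_0^n$. In the other terms, rounding each $u_j$ changes $U_1$ by $O(R^{-2})$. Therefore,
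\[
\kZ(U)=(1+O(R^{-2}))\,\hat W_0^{\,n}\sum_{u\in\{0,1\}^n}\exp\Big(-R\sum_{jl\in E(\Gamma)}u_j(1-u_l)\Big).
\]
The exponent vanishes exactly when the left vertices with $u_j=1$ and the right vertices with $u_l=0$ form an independent set. The remaining terms sum to at most $2^n\e^{-R}$. So $\kZ(U)/\hat W_0^{\,n}$ approximates the number of independent sets of $\Gamma$ to relative error $\varepsilon$. \qed

\section{Ferromagnetic two-spin systems: Proof of Theorems \ref{thm-two} and \ref{thm-alt}}\label{sec-two}

We identify the field $(1,x)$ and its multiples with the number $x$. A loop multiplies the field of its vertex by $\beta/\gamma$. A pendant vertex with field $x$ multiplies it by $(1+\beta x)/(\gamma+x)\in(1/\gamma,\beta)$. When $\beta<1$, every loop used below can be replaced by a leaf, which gives the statements for simple graphs.

\subsection{Simulating small fields}

\begin{lem}[All small fields can be simulated]\label{lem-field}
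There is an $x_0>0$ with the following property. For $x$ in any fixed compact subset of $(0,x_0)$, one can construct, in time polynomial in $1/\varepsilon$, a tree with loops whose attachment changes the field of a vertex from $\lambda$ to $x$, up to relative error $\varepsilon$.
\end{lem}

\begin{proof}
Let $\kL$ be the set of $t$ such that attaching some tree with loops multiplies the field by $\e^{-t}$. It is closed under addition, and one loop gives an element $t_*>0$. Adding an edge at the root shows that $t\in\kL$ implies $\log\gamma-\delta(t)\in\kL$, where
\[
\delta(t)=\log\frac{1+\beta\lambda\e^{-t}}{1+\lambda\e^{-t}/\gamma},\qquad\delta(t)\asymp-\delta'(t)\asymp\e^{-t}\quad(t\ge0).
\]
In particular, $\kL$ contains distinct positive numbers that are arbitrarily close to each other. By closure under addition, $g(t)=\sup_{s\ge t}\dist(s,\kL)$ tends to zero as $t\to\infty$.

Let $s\ge t+\log\gamma$, and let $\zeta>g(t)$ be small. Choose $r\in\kL$ at distance less than $\zeta$ from $s-\log\gamma+2\zeta$. Then
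\begin{equation}\label{step}
s=r+\log\gamma-\delta(s')\qquad\text{with}\qquad\zeta<\delta(s')<3\zeta,
\end{equation}
so $s'=\log(1/\zeta)+O(1)$. Approximating $s'$ in $\kL$ with error $z\le t_*$ gives an approximation of $s$ with error at most $C\zeta z$. Hence
\[
g(t+\log\gamma)\le C\zeta\,g(\log(1/\zeta)-C).
\]
Unless $g$ eventually vanishes, the choice $\zeta=2g(t)$ shows that $g(t+\log\gamma)/g(t)\to0$. In either case, $g(t)=o(\e^{-t})$.

We can therefore fix $t_0$ such that $\zeta=\delta(t_0)/3$ satisfies $\zeta>g(t_0-\log\gamma)$ and $C\zeta\le\frac12$. Every $s\ge t_0$ then has a representation \eqref{step} with $s'\in[t_0,t_0+C]$. Iterate $j$ times and round the last target to a multiple of $t_*$. The error is at most $2^{-j}t_*$. By compactness, for bounded $s$ all the numbers $r$ can be taken from one finite subset of $\kL$. So the construction is efficient, and $x_0=\lambda\e^{-t_0}$ works.
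\end{proof}

Define $Y$ and $K$ as in Section \ref{sec-prelim}, with $\kO$ the cone of fields $x\in(0,x_0)$. Then $y_a\propto(1,\eta_a)$ with $\eta_a=(1+\beta x)/(\gamma+x)$ for some $x\in(0,\beta x_0)$. We take $x_0$ small enough that
\begin{equation}\label{eta}
1/\gamma<\eta_a<1,\qquad a=1,2 .
\end{equation}

Call a cell {\em uniform} if all its vertices have field $\lambda$. The weight of an attached tree can be computed exactly. So Lemma \ref{lem-field} and Proposition \ref{prop-hard}(ii) give:
\begin{equation}\label{unihard}
\text{if a uniform cell has $\chi(H)>K$, then $\Ferro(\beta,\gamma,\lambda)$ is \BIS-hard.}
\end{equation}

\subsection{Alternating regimes: Proof of Theorem \ref{thm-alt}}
In the variables $2\sigma_v-1$, the system is an Ising model with coupling $J=\frac14\log(\beta\gamma)$ and local fields
\begin{equation}\label{ising}
b_v=\tfrac12\log\lambda-\tfrac14\deg(v)\log(\gamma/\beta).
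\end{equation}

{\em Proof of (i).} On a $d$-regular graph all $b_v$ vanish, and $d>d_c$ means that $(d-1)\tanh J>1$. Take $d$-regular expanders converging locally to the tree, such as typical random regular graphs. Let $\Omega_+$ be the event that most spins equal $1$, and let $\Omega_-$ be its complement.

We use the results of Montanari, Mossel and Sly \cite[Theorems 2.4 and 2.5]{MMS}. Both events have probability tending to $\frac12$. Given $\Omega_\pm$, the empirical law of $(\sigma_u,\sigma_v)$ over directed edges converges in probability to the edge marginal $\pi_\pm$ of the plus or minus state on the tree. A global flip exchanges $\pi_+$ and $\pi_-$, and $\pi_+(1,1)>\pi_+(0,0)$.

Deleting a bounded number of edges and adding a bounded number of terminals changes the measure by a bounded density. So the convergence persists, uniformly over such modifications. We use only terminals with field $\eta=\eta_1$. Let $\Theta$ be the log-odds of $\Omega_+$, and let $\E_\pm$ be the expectations given $\Omega_\pm$, in the modified system.

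Adding a terminal at $v$ multiplies the weight of $\Omega_\pm$ by $\E_\pm\eta^{\sigma_v}$. Averaging over $v$ and using $\eta<1$, we see that some $v$ lowers $\Theta$ by at least a constant $c>0$. Similarly, deleting some edge raises $\Theta$ by at least $c$, because
\[
\pi_+(1/A)-\pi_-(1/A)=\big(\pi_+(1,1)-\pi_+(0,0)\big)(1/\beta-1/\gamma)>0 .
\]
Here $c$ does not depend on the number of modifications, once the graph is large enough.

Fix $j$, and delete $j$ edges in this way. Let $k$ be the least number of terminals with which $\Theta\le0$ can then be reached. Each modification changes $\Theta$ by $O(1)$, so $k\asymp j$ for large $j$. Place $k$ terminals so as to minimize $\Theta$. By the minimality of $k$, we have $\log\eta\le\Theta\le0$, so both phases have probability bounded below.

Removing any one terminal raises $\Theta$ by at least $c$, since otherwise moving it would lower the minimum. Removing terminal $i$ multiplies the weight of $\Omega_\pm$ by $\E_\pm\eta^{-\sigma_{v_i}}$. Hence $\E_+\sigma_{v_i}-\E_-\sigma_{v_i}\ge c'$ for all $i$, and $\Var(\sum_i\sigma_{v_i})\ge c''k^2$. This uniform cell has $\chi\ge c''k$, which exceeds $K$ for large $j$. Now apply \eqref{unihard}. \qed

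\medskip
{\em Proof of (ii).} By \eqref{ising}, a vertex of degree $r$ has
\[
|b_v|=\tfrac14|d+\tfrac12-r|\log(\gamma/\beta)\ge\frac{(r+1)\log(\gamma/\beta)}{8(d+2)} .
\]
For large $\gamma/\beta$ this exceeds $Jr$, and the total influence of the neighbors on $v$ is at most $Jr/\cosh^2(|b_v|-Jr)\le\frac12$, uniformly in $r$. So Dobrushin's condition holds on every multigraph, and $\tmix=O(n\log n)$. Edge deletion, as in Section \ref{sec-verify}, gives an FPRAS. \qed

\subsection{The dichotomy: Proof of Theorem \ref{thm-two}}
The problem always reduces to \BIS{}, and the case $\lambda(\beta-1)>\gamma-1$ is in \cite{LLZ}. In view of \eqref{unihard}, two cases remain.

\medskip
{\em The case $\lambda(\beta-1)=\gamma-1$.} Here $\lambda>1$. By induction, a path with $L$ edges acts, up to a constant, as one edge with parameters $\beta_L=1+\varepsilon_L$ and $\gamma_L=1+\lambda\varepsilon_L$, where
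\[
\varepsilon_1=\beta-1,\qquad\varepsilon_{L+1}=\frac{\lambda\varepsilon_1\varepsilon_L}{1+\lambda+\lambda\varepsilon_1+\lambda\varepsilon_L}.
\]
So $\varepsilon_L$ decays geometrically. A cycle of length $L$ through a vertex multiplies its field by $\beta_L/\gamma_L$, which is below $1$ by an amount of order $\varepsilon_L$. Hence any fixed field in $(0,\lambda)$ can be simulated to accuracy $\varepsilon$ by $O(1/\varepsilon)$ cycles of length $O(\log(1/\varepsilon))$.

Let $d_L$ be the least integer above $d_c(\beta_L,\gamma_L)$, so that $d_L\sim4/((1+\lambda)\varepsilon_L)$. Put $\lambda_L=(\gamma_L/\beta_L)^{d_L/2}$. Then
\[
\log\lambda_L\to\frac{2(\lambda-1)}{\lambda+1}<\log\lambda .
\]
For a large fixed $L$, the problem $\Ferro(\beta_L,\gamma_L,\lambda_L)$ therefore reduces to $\Ferro(\beta,\gamma,\lambda)$. It is \BIS-hard by Theorem \ref{thm-alt}(i).

\medskip
{\em The case $\lambda(\beta-1)<\gamma-1$, with $\chi\le K$ on uniform cells.} For $\zeta\in(0,1)$ and $z=(1,1/\gamma)^{\mathsf T}$,
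\[
A=\zeta\gamma\,zz^{\mathsf T}+(1-\zeta)\one\one^{\mathsf T}+\diag(r_0,r_1),
\]
where $r_0=(1-\zeta)(\gamma-1)$ and $r_1=\beta-1+\zeta(1-1/\gamma)$. We choose $\zeta$ such that $0\le\lambda r_1\le r_0$. If $\beta\ge1$, any small $\zeta$ works. If $\beta<1$, take $\zeta=(1-\beta)/(1-1/\gamma)$, which lies in $(0,1)$ and gives $r_1=0$.

Split the diagonal part as
\[
\diag(r_0,r_1)=\lambda r_1\,\diag(1,1/\lambda)+(r_0-\lambda r_1)\,\diag(1,0),
\]
and call the first term the merge outcome. By \eqref{eta}, $z$ is a combination of $y_1$, $y_2$ and $(1,0)^{\mathsf T}$ with positive coefficients. Expand $zz^{\mathsf T}$ accordingly and discard zero terms. This is a decomposition as in Section \ref{sec-reveal}.

In any history, the merged edges form a forest. Contracting a tree with $j$ vertices gives a vertex with field $\lambda^j\lambda^{-(j-1)}=\lambda$. Every other outcome deletes its edge, and at each end adds a terminal, pins the spin to $0$, or does nothing. Pinning to $0$ is the limit of adding many loops. So each $\mu_\tau$ is a limit of measures of uniform cells, and (C2) holds.

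Under a complete history the merged classes are independent, and each has effective field at most $\lambda$, by \eqref{eta} and $\beta<\gamma$. Every $\mu_\tau$ is a mixture of such measures. Hence $\mu_\tau(\sigma_u=\sigma_v=0)\ge(1+\lambda)^{-2}$. Since $A_\omega(0,0)>0$ for every outcome, (C1) holds.

Consider the chain that, given $\sigma$, generates a complete history $\tau_m$ and then resamples $\sigma$ from $\mu_{\tau_m}$. A step takes polynomial time. The chain is reversible with respect to $\mu$ and positive semidefinite, with Dirichlet form $\E\,\Var_{\mu_{\tau_m}}(f)$. By Proposition \ref{prop-var}, its spectral gap is at least $(\e m)^{-C}$. As $\min\mu\ge\e^{-C(n+m)}$, it mixes in polynomial time. Edge deletion again gives an FPRAS. \qed

\begin{thebibliography}{99}
\small
\bibitem{ALO} N. Anari, K. Liu and S. Oveis Gharan. Spectral independence in high-dimensional expanders and applications to the hardcore model. FOCS 2020.
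\bibitem{BM} E. Bierstone and P. Milman. Semianalytic and subanalytic sets. {\em Publ. Math. IH\'ES} 67 (1988).
\bibitem{BGPZ} A. Blanca, R. Gheissari, H. Park and X. Zhang. Rapid mixing of Potts Glauber dynamics throughout uniqueness. arXiv:2610.42059.
\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy. {\em Real Algebraic Geometry}. Springer, 1998.
\bibitem{CHK} V. H. Can, R. van der Hofstad and T. Kumagai. Glauber dynamics for Ising models on random regular graphs: cut-off and metastability. arXiv:1912.07798.
\bibitem{CCYZ} X. Chen, Z. Chen, Y. Yin and X. Zhang. Rapid mixing at the uniqueness threshold. STOC 2025.
\bibitem{CJMYZ} X. Chen, Z. Ju, T. Miao, Y. Yin and X. Zhang. Edge-tilting field dynamics: rapid mixing at the uniqueness threshold and optimal mixing for Swendsen-Wang dynamics. arXiv:2604.10525.
\bibitem{CE} Y. Chen and R. Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. FOCS 2022.
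\bibitem{COG} A. Coja-Oghlan, A. Galanis, L. A. Goldberg, J. B. Ravelomanana, D. \v Stefankovi\v c and E. Vigoda. Metastability of the Potts ferromagnet on random regular graphs. {\em Comm. Math. Phys.} 401 (2023).
\bibitem{DGGJ} M. Dyer, L. A. Goldberg, C. Greenhill and M. Jerrum. The relative complexity of approximate counting problems. {\em Algorithmica} 38 (2004).
\bibitem{ES} R. Edwards and A. Sokal. Generalization of the Fortuin-Kasteleyn-Swendsen-Wang representation and Monte Carlo algorithm. {\em Phys. Rev. D} 38 (1988).
\bibitem{FGY} W. Feng, H. Guo and Y. Yang. Fast counting and sampling for ferromagnetic two-spin systems. arXiv:2607.05248.
\bibitem{GSV15} A. Galanis, D. \v Stefankovi\v c and E. Vigoda. Inapproximability for antiferromagnetic spin systems in the tree nonuniqueness region. {\em J. ACM} 62 (2015).
\bibitem{GSV16} A. Galanis, D. \v Stefankovi\v c and E. Vigoda. Inapproximability of the partition function for the antiferromagnetic Ising and hard-core models. {\em Combin. Probab. Comput.} 25 (2016).
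\bibitem{GSVY} A. Galanis, D. \v Stefankovi\v c, E. Vigoda and L. Yang. Ferromagnetic Potts model: refined \#BIS-hardness and related results. {\em SIAM J. Comput.} 45 (2016).
\bibitem{GJ07} L. A. Goldberg and M. Jerrum. The complexity of ferromagnetic Ising with local fields. {\em Combin. Probab. Comput.} 16 (2007).
\bibitem{GJ12} L. A. Goldberg and M. Jerrum. Approximating the partition function of the ferromagnetic Potts model. {\em J. ACM} 59 (2012).
\bibitem{GJP} L. A. Goldberg, M. Jerrum and M. Paterson. The computational complexity of two-state spin systems. {\em Random Structures Algorithms} 23 (2003).
\bibitem{GLL} H. Guo, J. Liu and P. Lu. Zeros of ferromagnetic 2-spin systems. SODA 2020.
\bibitem{GL} H. Guo and P. Lu. Uniqueness, spatial mixing, and approximation for ferromagnetic 2-spin systems. arXiv:1511.00493.
\bibitem{JS} M. Jerrum and A. Sinclair. Polynomial-time approximation algorithms for the Ising model. {\em SIAM J. Comput.} 22 (1993).
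\bibitem{KPPY} A. Kuchukova, M. Pappik, W. Perkins and C. Yap. Fast and slow mixing of the Kawasaki dynamics on bounded-degree graphs. {\em Random Structures Algorithms} 67 (2025).
\bibitem{LPW} D. Levin, Y. Peres and E. Wilmer. {\em Markov Chains and Mixing Times}. AMS, 2009.
\bibitem{LLY} L. Li, P. Lu and Y. Yin. Correlation decay up to uniqueness in spin systems. SODA 2013.
\bibitem{LLZ} J. Liu, P. Lu and C. Zhang. The complexity of ferromagnetic two-spin systems with external fields. RANDOM 2014; arXiv:1402.4346.
\bibitem{MMS} A. Montanari, E. Mossel and A. Sly. The weak limit of Ising models on locally tree-like graphs. {\em Probab. Theory Related Fields} 152 (2012); arXiv:0912.0719.
\bibitem{MWW} E. Mossel, D. Weitz and N. Wormald. On the hardness of sampling independent sets beyond the tree threshold. {\em Probab. Theory Related Fields} 143 (2009).
\bibitem{SST} A. Sinclair, P. Srivastava and M. Thurley. Approximation algorithms for two-state anti-ferromagnetic spin systems on bounded degree graphs. {\em J. Stat. Phys.} 155 (2014).
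\bibitem{S08} A. Sly. Uniqueness thresholds on trees versus graphs. {\em Ann. Appl. Probab.} 18 (2008).
\bibitem{S10} A. Sly. Computational transition at the uniqueness threshold. FOCS 2010.
\bibitem{SS} A. Sly and N. Sun. Counting in two-spin models on $d$-regular graphs. {\em Ann. Probab.} 42 (2014).
\bibitem{W} D. Weitz. Counting independent sets up to the tree threshold. STOC 2006.
\bibitem{ZCH} H. Zhu, L. Chen and M. Hayashi. Additivity and non-additivity of multipartite entanglement measures. {\em New J. Phys.} 12 (2010).
\end{thebibliography}

\end{document}
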